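\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\HH}{\mathbb H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\wt}{\widetilde}
\newcommand{\ext}{{\textstyle\bigwedge^2}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{section}

\title[Hyperbolic L-space knots and algebraic knots]{No hyperbolic L-space knot is concordant to a linear combination of algebraic knots}
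\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that no hyperbolic L-space knot is smoothly concordant to a linear combination of algebraic knots. The argument also shows that algebraic knots are linearly independent in the topological concordance group.
\end{abstract}
\maketitle

\section{Overview}
Links of unibranched plane curve singularities, known as algebraic knots, are L-space knots. They are expected to account for very little of the subgroup that L-space knots span in the concordance group. Indeed, Baker \cite{Baker} and Abe--Tagami \cite{AT}, building on Miyazaki \cite{Miyazaki}, observed that the slice-ribbon conjecture would make all prime strongly quasipositive fibered knots linearly independent.

Unconditional results have been about special families. Wang \cite{Wang} found iterated torus L-space knots that are independent modulo algebraic knots. Borodzik and Teragaito \cite{BT} used the $\Upsilon$ function to show that an infinite family $K_n$ of hyperbolic L-space knots, and 96 census knots, are not smoothly concordant to linear combinations of algebraic knots. Teragaito \cite[Question 1.2]{Teragaito} asked whether a hyperbolic L-space knot can be concordant to a torus knot. The knot Floer complex cannot decide this for an L-space knot whose Alexander polynomial is that of a torus knot.

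Our main result covers all hyperbolic L-space knots at once.

\begin{theorem}\label{thm:main}
No hyperbolic L-space knot is smoothly concordant to a linear combination of algebraic knots. More generally, this holds for every connected sum of an odd number of hyperbolic strongly quasipositive fibered knots.
\end{theorem}
\begin{proof}[Plan of the proof]
Such a concordance gives a slice disc exterior $W$. A Cheeger--Gromov $\rho$-invariant counts the Dehn twists in the monodromy that survive in a quotient of $\pi_1W$. For algebraic knots all twists have the same sign, and this forces the homology of the hyperbolic fiber to inject into the Alexander module of $W$. The planarity argument of Casson and Gordon \cite{CG} then shows that the whole fiber group injects into a residually solvable quotient of $\pi_1W$.

Over the skew field of this quotient, the first homology of the hyperbolic fiber has odd dimension. By duality, it must share a composition factor with the rest of $\partial W$, which is a graph manifold. On the factors of a graph manifold the monodromy has bounded orbits. An estimate in hyperbolic space shows that the hyperbolic fiber has no such factor.
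\end{proof}

The only smooth input is that the slice genus of a strongly quasipositive knot equals its genus, so much of the theorem survives in the topological category. A \emph{graph knot} is a knot obtained from the unknot by cabling and connected sums. Graph knots are fibered, and they include all linear combinations of algebraic knots.

\begin{theorem}\label{thm:top}
Let $K$ be a hyperbolic fibered knot.
\begin{enumerate}
\item If $J_\pm$ are connected sums of algebraic knots and $K\#J_-$ is topologically concordant to $J_+$, then $g(K)>g(J_+)-g(J_-)$.
\item If $\Delta_K$ has no factor $f(t)f(t^{-1})$ with $f$ a non-unit of $\Q[t^{\pm1}]$, then $K$ is not topologically concordant to any graph knot.
\end{enumerate}
\end{theorem}

Part (2) applies to the hyperbolic L-space knots of Baker and Kegel \cite{BK} with Alexander polynomials $(t^{4n+5}+1)(t^{4n+2}+1)/(t+1)(t^2+1)$. These knots have the same knot Floer complexes as cables of torus knots.

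The first step of the plan also answers a question of Rudolph \cite{Rudolph}.

\begin{theorem}\label{thm:rudolph}
The nontrivial algebraic knots are linearly independent in the topological concordance group.
\end{theorem}

This was known for torus knots \cite{Litherland} and for certain families of cables \cite{HKL,CKP}. It fails in the algebraic concordance group \cite{LM}.

Borodzik and Teragaito proved that a subsequence of their knots is linearly independent. They left open whether the $K_n$ generate a $\Z^\infty$ summand modulo algebraic knots. A closer look at their signature argument settles this.

\begin{theorem}\label{thm:summand}
The knots $K_n$, $n\ge1$, of \cite{BT} freely generate a $\Z^\infty$ summand of the smooth, and of the topological, concordance group modulo algebraic knots.
\end{theorem}

Our methods do not treat even multiples in Theorem~\ref{thm:main}, nor do they give its topological version for every hyperbolic L-space knot.

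Section~\ref{sec:review} collects the background. Section~\ref{sec:algebraic} deals with algebraic knots and proves Theorem~\ref{thm:rudolph}. The planarity argument is in Section~\ref{sec:loop}, and the hyperbolic estimate is in Section~\ref{sec:estimate}. Theorems~\ref{thm:main} and~\ref{thm:top} are proved in Section~\ref{sec:parity}, and Theorem~\ref{thm:summand} in Section~\ref{sec:kn}.

\section{Review of slice disc exteriors}\label{sec:review}
Let $W$ be the exterior of a locally flat slice disc for a fibered knot. The zero surgery $M=\partial W$ fibers over the circle, with closed fiber $\Sigma$ and monodromy $\phi$. If $K$ is a connected summand of the knot, then its exterior $X_K$ lies in $M$ and its fiber $F_K$ lies in $\Sigma$.

Put $\pi=\pi_1W$, and let $\deg\colon\pi\to\Z$ be the abelianization, with kernel $\pi'$. Let $W_\infty$ be the infinite cyclic cover, $t$ a meridian, and
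\[H=H_1(W_\infty;\Q).\]
Since $W$ is a homology circle, $H_i(W_\infty;\Q)$ is finite-dimensional, and $t-1$ acts invertibly on it for $i\ge1$ \cite{Milnor}. In particular the $t$-invariant class $[\Sigma]$ vanishes in $H_2(W_\infty;\Q)$.

A group is \emph{PTFA} if it has a finite normal series with torsion-free abelian quotients. By \cite[Proposition 2.10]{COT}, applied to $W$ relative to a meridian, $W$ is $L^2$-acyclic for every homomorphism to a PTFA group through which $\deg$ factors.

\subsection*{Duality}
Put $\pi'_0=\pi'$, $\pi'_{n+1}=\ker(\pi'_n\to H_1(\pi'_n;\Q))$ and $\pi'_\infty=\bigcap_n\pi'_n$. For $0\le n\le\infty$ let $\Gamma_n=\pi/\pi'_n$ and $\Gamma'_n=\pi'/\pi'_n$. These groups are PTFA for finite $n$, and locally indicable for all $n$. The manifold $W$ is $L^2$-acyclic over $\Gamma_\infty$ too, because $L^2$-Betti numbers converge along a residual chain with amenable quotients \cite{Schick}.

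Let $\cU_n$ be the algebra of operators affiliated with the von Neumann algebra of $\Gamma'_n$; see \cite[Chapter 8]{Lueck}. For a locally indicable group, the division closure of the group ring in this algebra is a skew field \cite{JL}. Denote the division closure of $\Q\Gamma_n'$ by $\K_n$; thus $\K_0=\Q$.

The skew Laurent ring $R_n=\K_n[t^{\pm1}]$ is a principal ideal domain containing $\Z\Gamma_n$. Its field of fractions lies in the division closure of $\Q\Gamma_n$, so ranks over $R_n$ are $L^2$-Betti numbers. Hence $H_*(W;R_n)=H_*(W_\infty;\K_n)$ is finite-dimensional over $\K_n$. The next lemma is a form of Milnor duality; compare \cite{CG,COT}.

\begin{lemma}\label{lem:lagrangian}
The kernel $P_n$ of the map $H_1(\Sigma;\K_n)=H_1(M;R_n)\to H_1(W;R_n)$ is an $R_n$-submodule with $P_n=P_n^\perp$ for the intersection form of $\Sigma$.
\end{lemma}
\begin{proof}
Under Poincar\'e duality, $P_n^\perp$ corresponds to the image of $H^1(W_\infty;\K_n)$ in $H^1(\Sigma;\K_n)$. This image is isotropic for the cup product, since $[\Sigma]=0$. So $P_n^\perp\subset P_n$.

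Let $h_i=\dim H_i(W;R_n)$ and $k=\dim H_0(\Sigma;\K_n)=\dim H_2(\Sigma;\K_n)$. Duality and universal coefficients over $R_n$ give $\dim H_i(W,M;R_n)=h_{3-i}$. The two halves of the exact sequence of $(W,M)$ now show that the dimension and the codimension of $P_n$ both equal $k-h_0+h_1-h_2+h_3$.
\end{proof}

\subsection*{Nilpotent quotients}
For a finite-dimensional $\Q[t^{\pm1}]$-module $E$, let $E^u$ be the generalized $1$-eigenspace of $t$, and let $x\mapsto x^u$ be the natural projection onto it.

\begin{lemma}\label{lem:nilpotent}
For every quotient module $A$ of $H$ there is a homomorphism $\varphi_A$ from $\pi$ to a PTFA group, through which $\deg$ factors, with the following properties.
\begin{enumerate}
\item For $x_i,y_i\in\pi'$, the element $\prod[x_i,y_i]$ is killed by $\varphi_A$ if and only if $(\sum x_i\wedge y_i)^u=0$ in $\ext A$.
\item If $K$ is a summand and $H_1(F_K;\Q)\to A$ is zero, then $\varphi_A$ kills $\pi_1F_K$.
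\item The subgroup $\pi'_2$ is killed by $\varphi_A$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathfrak n$ be the Lie algebra of the rational Malcev completion of $\pi'/[\pi',[\pi',\pi']]$. Its abelianization is $H$. By the five-term exact sequence, $[\mathfrak n,\mathfrak n]$ is the cokernel of $H_2(W_\infty;\Q)\to\ext H$. Since $t-1$ is invertible on $H$ and on $H_2(W_\infty;\Q)$, we get $\mathfrak n^u=(\ext H)^u$.

Give $\mathfrak a=A\oplus(\ext A)^u$ the bracket $[(a,z),(a',z')]=(0,(a\wedge a')^u)$. The projections of $\mathfrak n$ to $H$ and to $\mathfrak n^u$ define an equivariant Lie homomorphism $\mathfrak n\to\mathfrak a$. This gives $\varphi_A\colon\pi=\pi'\rtimes\Z\to\exp(\mathfrak a)\rtimes\Z$, which satisfies (1) and (3).

In the situation of (2), $\varphi_A$ induces an equivariant map $H_1(F_K;\Q)\to(\ext A)^u$. It vanishes, because $t-1$ is invertible on the source and nilpotent on the target.
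\end{proof}

\section{Dehn twists and algebraic knots}\label{sec:algebraic}
We recall the Cheeger--Gromov invariant $\rho(Y,\varphi)$ of a closed oriented $3$-manifold $Y$ with a homomorphism $\varphi\colon\pi_1Y\to\Gamma$; see \cite[Section 5]{COT} and \cite{Cha}. It changes sign with the orientation, and it is unchanged when $\Gamma$ is embedded in a larger group. If a topological $4$-manifold $Z$ has a homomorphism to $\Gamma$, then the $\rho$-invariants of its boundary components add up to $\sigma^{(2)}(Z)-\sigma(Z)$.

When $\Gamma$ comes with a map $\deg\colon\Gamma\to\Z$, put
\[d(Y,\varphi)=\rho(Y,\varphi)-\rho(Y,\deg\circ\varphi).\]
The ordinary signature cancels in this difference. So \emph{if $Z$ is $L^2$-acyclic both over $\Gamma$ and over $\Z$, then the values of $d$ on its boundary components add up to zero.}

Invariants of this kind were computed for products of Dehn twists in \cite{CHH}. For us the point is what happens when the twisting curve survives.

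\begin{lemma}\label{lem:twist}
There is a constant $\delta\ne0$ with the following property. Let a closed surface be the union of $F_0$ and $F_1$ along a circle. Let $\psi$ be a homeomorphism that preserves $F_0$ and restricts on $F_1$ to a product $\prod\tau_c^{k_c}$ of Dehn twists about disjoint separating curves. Let $\varphi$ map the fundamental group of the mapping torus $M_\psi$ to a torsion-free group $\Gamma$. Assume that $\varphi(\pi_1F_0)=1$ and that $\deg\circ\varphi$ is a nonzero multiple of the fibration class. Then
\[d(M_\psi,\varphi)=\delta\sum_{\varphi(c)\ne1}k_c.\]
\end{lemma}
\begin{proof}
Let $Y$ be the mapping torus of a Dehn twist of the torus about a curve $c$. We need two values of $\rho$ for $Y$.

First, $Y$ is a circle bundle over a torus, with fiber $c$ and Euler number $\pm1$. A homomorphism that kills $c$ and has infinite image extends over the disc bundle and makes it $L^2$-acyclic. So all such homomorphisms have the same $\rho$-invariant, equal to $\pm1$.

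Second, an injective homomorphism has $\rho=\pm\frac23$, the value of Meyer's function \cite{Meyer}. To see this, remove neighborhoods of the twelve nodal fibers from a rational elliptic surface. What remains is a torus bundle of signature $-8$, whose universal cover is $L^2$-acyclic. Its boundary consists of twelve $\pi_1$-injective copies of $Y$, all oriented alike.

Now let $c$ be one of the twisting curves, and let $T\subset M_\psi$ be the torus swept out by a parallel copy of it. Write $\pi_1T=\langle c,h\rangle$, where $h$ goes once around the base. Let $f\colon T\to T$ fix $c$ and send $h$ to $hc^{\pm1}$. Attach $T\times I\times I$ to the top of $M_\psi\times I$ along two parallel copies of $T\times I$, using the identity on one and $f$ on the other. For a suitable sign in $f$, this is an oriented cobordism $Z$ from $M_\psi$ to $M_{\psi'}\sqcup\pm Y$. Here $\psi'$ has one twist about $c$ fewer than $\psi$, and the sign of $Y$ is determined by the handedness of that twist.

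The kernel of $\varphi$ on $\pi_1T$ is trivial or $\langle c\rangle$, so $f$ induces an automorphism of $\varphi(\pi_1T)$. Hence $\varphi$ extends over $Z$, with values in the corresponding HNN extension of $\Gamma$. This group is torsion-free and contains $\Gamma$. We give its stable letter degree zero. The pair $(\psi',\varphi)$ again satisfies the hypotheses, with the same surviving curves, since on each side of $T$ the homomorphism has only been conjugated.

The spaces $M_\psi$ and $T$ are $L^2$-acyclic for both coefficient systems \cite[Theorem 1.39]{Lueck}, and therefore so is $Z$. If $\varphi(c)=1$, then $d(Y,\varphi)=0$. Otherwise $\varphi$ is injective on $\pi_1Y$, and $d(Y,\varphi)$ is a fixed number of the form $\pm\frac23\pm1$. This defines $\delta$ and reduces the lemma to the case where all $k_c$ vanish.

In that case attach $D^2\times S^1\times I$ along $\partial F_0\times S^1\times I$. This is an $L^2$-acyclic cobordism to two mapping tori, whose fibers are the capped-off surfaces $\widehat F_0$ and $\widehat F_1$. On the first, the image of $\varphi$ is infinite cyclic and $\deg$ is injective on it, so $d=0$. The second is $\widehat F_1\times S^1$, and the image of $\varphi$ is $\varphi(\pi_1\widehat F_1)\times\Z$. Reflecting the circle shows that both of its $\rho$-invariants vanish.
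\end{proof}

We next recall the structure of algebraic knots from \cite{EN}. A nontrivial algebraic knot is $J=J_k$, where $J_0$ is the unknot and $J_i$ is the $(p_i,q_i)$-cable of $J_{i-1}$. The parameters satisfy $p_i\ge2$, $q_1>p_1$ and $q_{i+1}>p_ip_{i+1}q_i$. Put
\[d_i=p_{i+1}\cdots p_k,\qquad w_i=\frac1{p_iq_i}-\frac{p_{i+1}}{q_{i+1}}\quad(i<k),\qquad w_k=\frac1{p_kq_k}.\]
All the $w_i$ are positive.

The fiber $F_J$ meets the torus $\partial X_{J_i}$ in $d_i$ longitudes. They are permuted cyclically by the monodromy, and they bound disjoint copies of $F_{J_i}$. Let $E_i\subset H_1(F_J;\Q)$ be spanned by the homology of these copies. The characteristic polynomial of $t$ on $E_i$ is $\Delta_{J_i}(t^{d_i})$. On the orthogonal complement of $E_{i-1}$ in $E_i$ it is $\Delta_{T_{p_i,q_i}}(t^{d_i})$, a product of distinct cyclotomic polynomials.

Suppose that $X_J\subset M$. In meridian--longitude coordinates, the Seifert fibers on the two sides of $\partial X_{J_i}$ are $p_iq_i\mu+\lambda$ and $q_{i+1}\mu+p_{i+1}\lambda$; for $i=k$ the second one is $\mu$. Since $\deg\mu=d_i$, their multiples of degree $N$ differ by $Nw_i/d_i$ longitudes. So, for suitably divisible $N$, the map $\phi^N$ acts on $F_J$ by $Nw_i/d_i$ Dehn twists about each of the $d_i$ curves, for every $i$. All these twists have the same handedness, which is reversed for the mirror image of $J$.

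In a connected sum of algebraic knots and their mirror images, a \emph{stage} $s$ is a choice of a summand and of an index $i$. It has a subspace $E_s$, a weight $w_s$, and a sign $\epsilon_s$, which is $-1$ for mirrored summands and $1$ otherwise. For a symplectic space $E$ with symplectic basis $x_j,y_j$, write $\omega(E)=\sum x_j\wedge y_j$.

\begin{proposition}\label{prop:relation}
Let $W$ be a slice disc exterior for $L\#J$, where $L$ is fibered and $J$ is a sum of algebraic knots and their mirror images. Let $A$ be a quotient module of $H$ such that $H_1(F_L;\Q)\to A$ is zero. Then $\sum\epsilon_sw_s=0$, where the sum is over the stages of $J$ for which $\omega(E_s)$ has nonzero image in $\ext A$.
\end{proposition}
\begin{proof}
The $N$-fold cyclic cover of $W$ is $L^2$-acyclic for $\varphi_A$ and for $\deg$, and its boundary is $M_{\phi^N}$. Hence $d(M_{\phi^N},\varphi_A)=0$. By Lemma~\ref{lem:nilpotent}(2) we may apply Lemma~\ref{lem:twist} with $F_0=F_L$.

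A curve of the stage $s$ is a product of commutators. Its class in $\ext A$ is fixed by $t^{d_s}$, and the average of the orbit of this class is the image of $\pm\omega(E_s)/d_s$. By Lemma~\ref{lem:nilpotent}(1), the curve survives exactly when this image is nonzero. The total twisting of the stage is $\epsilon_sNw_s$, up to an overall sign.
\end{proof}

\begin{corollary}\label{cor:inject}
Let $W$ be a slice disc exterior for $L\#J$, where $L$ is fibered and $J$ is a sum of algebraic knots or the mirror image of such a sum. Then $g(J)\le g(L)$. If equality holds, then $H_1(F_L;\Q)\to H$ is injective.
\end{corollary}
\begin{proof}
Let $A$ be the cokernel of $H_1(F_L;\Q)\to H$. All terms in Proposition~\ref{prop:relation} have the same sign, so every $\omega(E_s)$ vanishes in $\ext A$. Taking differences, the same holds for $\omega(E)$, where $E$ is the orthogonal complement of $E_{i-1}$ in $E_i$ in any summand.

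The module $E$ is an orthogonal sum of pairwise non-isomorphic simple modules, each of them symplectic. The kernel of $E\to A$ is a sum of some of these, and the sum of the others injects. So the vanishing of $\omega(E)$ forces $E\to A$ to be zero. Thus $H_1(F_J;\Q)\to A$ is zero, and $H_1(F_L;\Q)$ has the same image in $H$ as $H_1(\Sigma;\Q)$. By Lemma~\ref{lem:lagrangian} with $n=0$, this image has dimension $g(L)+g(J)$. Both claims follow.
\end{proof}

Let $Z(J)\subset\Q/\Z$ be the set of those $x$ for which $\Delta_J(e^{2\pi ix})=0$.

\begin{lemma}\label{lem:roots}
A nontrivial algebraic knot $J$ is determined by $Z(J)$. Moreover, $Z(J)$ is not invariant under translation by $1/\ell$ for any prime $\ell$.
\end{lemma}
\begin{proof}
Write $J$ as the $(p,q)$-cable of $J'$, with parameters as above. Then $Z(J)=Z_1\cup Z_2$, where
\[Z_1=\{x: pqx=0,\ px\ne0,\ qx\ne0\},\qquad Z_2=\{x:px\in Z(J')\}.\]
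By induction, the elements of $Z_2$ have order less than $q$, and the largest order in $Z(J)$ is $pq$. Neither $1/p$ nor $1/q$ lies in $Z(J)$.

It follows that $q$ is the largest divisor $e$ of $pq$ with $1/e\notin Z(J)$. So $Z(J)$ determines $p$ and $q$. Every $y\in\Q/\Z$ can be written as $px$ with $x\notin Z_1$, and hence $Z(J')=p\cdot(Z(J)\setminus Z_1)$. The first claim follows by induction.

If $\ell\nmid pq$, then $1/pq+1/\ell$ has too large an order to lie in $Z(J)$. If $\ell\mid q$, then $1/p+1/\ell\in Z(J)$, whereas $1/p\notin Z(J)$. If $\ell\mid p$, use $1/q$ in the same way.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rudolph}]
Let $J_\pm$ be sums of algebraic knots, and let $W$ be a slice disc exterior for $J_+\#-J_-$. Applying Corollary~\ref{cor:inject} in both directions, we find that $g(J_+)=g(J_-)$ and that the homology of each of the two fibers injects into $H$. In particular every $E_s$ injects.

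Let $Z_s\subset\Q/\Z$ be the set of eigenvalues of $t$ on $E_s$. For a finite Galois-invariant set $\Theta\subset\Q/\Z$, let $A$ be the quotient of $H$ by the primary components with eigenvalues in $\Theta$. Then $\omega(E_s)$ vanishes in $\ext A$ if and only if $Z_s\subset\Theta$. Apply Proposition~\ref{prop:relation}, with $L$ trivial, to $A$ and to $H$, and subtract. We obtain $\sum_{Z_s\subset\Theta}\epsilon_sw_s=0$ for all $\Theta$. By induction on $\Theta$,
\[\sum_{Z_s=\Theta}\epsilon_sw_s=0.\]
Take $\Theta=Z(J)$, where $J$ is a nontrivial algebraic knot. The set $Z_s$ is invariant under translation by $1/d_s$. So by Lemma~\ref{lem:roots}, $Z_s=\Theta$ holds exactly when $s$ is the last stage of a copy of $J$. These stages have equal weights. Therefore $J$ occurs equally often in $J_+$ and in $J_-$.
\end{proof}

\section{The planarity argument}\label{sec:loop}
The first half of the next proof is the argument of Casson and Gordon \cite{CG}. It uses Maskit's theorem \cite{Maskit}: if a regular cover of a compact orientable surface is planar, then its group is normally generated by powers of finitely many disjoint simple closed curves. For compressions of monodromies under ribbon concordance, see also \cite{AR}.

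\begin{proposition}\label{prop:loop}
Let $K$ be a summand such that $H_1(F_K;\Q)\to H$ is injective. Then $\pi_1X_K\to\Gamma_\infty$ is injective.
\end{proposition}
\begin{proof}
The kernel $N$ lies in $S=\pi_1F_K$ and is invariant under the monodromy. Let $x,y\in N$, and let $n$ be finite. Both elements lie in $\pi'_{n+1}$, so they vanish in $H_1(\pi'_n;\Q)=H_1(W_\infty;\Q\Gamma_n')$. Their classes in $H_1(\Sigma;\K_n)$ thus lie in $P_n$, and they pair to zero by Lemma~\ref{lem:lagrangian}.

This pairing is the image of the equivariant intersection number of $x$ and $y$, which lies in $\Z[S/N]\subset\Z\Gamma'_\infty$. As $n$ is arbitrary, that number is zero. So the cover of $F_K$ with group $N$ has zero intersection form, that is, it is planar.

Suppose that $N\ne1$. Since $S/N$ is torsion-free, Maskit's theorem shows that $N$ is normally generated by disjoint homotopically nontrivial simple closed curves $c_1,\dots,c_r$. By our assumption they are null-homologous in $F_K$. Hence $c_i$ bounds a subsurface $A_i\subset F_K$ of positive genus, and $N\subset[S,S]$.

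Put $E=H_1(F_K;\Q)$. Let $\Omega\subset\ext E$ be the span of the image of $N$ under $[x,y]\mapsto x\wedge y$. It is $t$-invariant and spanned by the classes $\omega(H_1(A_i))$. The intersection form embeds $\ext E$ in $\operatorname{End}E$, and these classes become, up to sign, the orthogonal projections onto the $H_1(A_i)$. Any two of the $A_i$ are nested or disjoint, so $\Omega$ is a subalgebra with a nonzero unit of its own. The monodromy acts by conjugation, so it fixes this unit.

Thus $\Omega^u\ne0$, and $\Omega^u$ injects into $\ext H$. On the other hand $N\subset\pi'_2$, so the image of $\Omega^u$ is zero by parts (1) and (3) of Lemma~\ref{lem:nilpotent} with $A=H$. This is a contradiction.
\end{proof}

\section{An estimate in hyperbolic space}\label{sec:estimate}
In this section $K$ is a hyperbolic fibered knot, $G=\pi_1X_K$ and $S=\pi_1F_K$. Lift an embedded closed cusp neighborhood to a family $\cB$ of disjoint horoballs in $\HH^3$. The complement of their interiors is the universal cover $\wt X$ of $X_K$. Put
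\[D=H_1(\wt X,\partial\wt X)=\ker(\Z\cB\to\Z).\]
A system of arcs that cuts $F_K$ into a disc gives generators $a_1,\dots,a_k$ of $D$ \emph{as a $\Z S$-module}. Each $a_i$ is a difference of two horoballs.

A homomorphism $u\colon D\to\C$ is the same as a function on $\cB$ up to a constant. Its energy at level $n$ is
\[\cE_n(u)=\sum_{g\in G,\ \deg g=n}\ \sum_{i=1}^k|u(ga_i)|^2\in[0,\infty].\]

\begin{proposition}\label{prop:capacity}
There is a constant $C$ such that, for all $u$, all $j$ and all integers $L\ge1$,
\[|u(a_j)|^2\le C L^{-5/4}\sum_{|n|\le L}\cE_n(u).\]
\end{proposition}

What matters is that the exponent exceeds $1$. Below, $C$ and $c$ denote positive constants independent of $u$ and $L$. Since $|u(a_j)|^2\le\cE_0(u)$, we may assume that $L$ is large.

Choose a smooth function $f$ on $\wt X$ with $f(gx)=f(x)+\deg g$. Extend it to be constant along the geodesic rays that run to the center of each horoball. Then $|df|\le C$ on $\wt X$, and $|df|\le Ce^s$ at depth $s$ in a horoball. Fix a point $o\in\HH^3$. We first show that $f$ spreads slowly.

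\begin{lemma}\label{lem:diffusion}
For $r\ge1$ let $\mathcal Y=\{y\in\wt X: d(o,y)\le r,\ L/4\le|f(y)|\le2L\}$. Then
\[\int_{\mathcal Y} e^{-2d(o,y)}\,dy\le Cr^2L^{-2}\log L.\]
\end{lemma}
\begin{proof}
Let $\beta$ equal $1$ up to depth $\log L$, vanish beyond depth $\log L+1$, and be linear in the depth in between. The function $\Phi=\beta e^{if/L}$ is a compactly supported section of a flat unitary line bundle on $\HH^3/G$. The cusp torus at depth $s$ has area $Ce^{-2s}$, so $\|\nabla\Phi\|^2\le CL^{-2}\log L$.

Let $\Delta\ge0$ be the Laplacian and $\kappa=1/r$. The operator $\kappa(\Delta+\kappa)^{-1}$ is given by integration over $\HH^3$ against the symmetric probability kernel
\[p(x,y)=\frac{\kappa\,e^{-\sqrt{1+\kappa}\,d(x,y)}}{4\pi\sinh d(x,y)}.\]
By the spectral theorem,
\[\frac12\int_{\HH^3/G}\int_{\HH^3}p(x,y)\,|\Phi(x)-\Phi(y)|^2\,dy\,dx=\langle\Delta(\Delta+\kappa)^{-1}\Phi,\Phi\rangle\le r\|\nabla\Phi\|^2.\]
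Restrict $x$ to a fixed small ball in $\wt X$, and $y$ to $\mathcal Y$. Then $|\Phi(x)-\Phi(y)|\ge c$ and $p(x,y)\ge cr^{-1}e^{-2d(o,y)}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:capacity}]
Choose a $G$-equivariant Lipschitz partition of unity $\{\psi_B\}_{B\in\cB}$, where $\psi_B=1$ on $B$ and $\psi_B$ is supported within a bounded distance of $B$. Put $\hat u=\sum u(B)\psi_B$. This function is constant on each horoball.

Let $\mathcal F$ be a compact fundamental set for $\wt X$. On $g\mathcal F$, the norm $|d\hat u|$ is bounded by $C\sum|u(gB-gB')|$, where $(B,B')$ runs over a fixed finite set. Each $B-B'$ is a $\Z S$-combination of the $a_i$. Summing over $g$, we get
\begin{equation}\label{eq:energy}
\int_{\{|f|\le L\}}|d\hat u|^2\le C\sum_{|n|\le2L}\cE_n(u).
\end{equation}

Write $a_j=B^+-B^-$, and let $\ell$ be the geodesic joining the centers of these horoballs. In cylindrical coordinates about $\ell$ the metric is $d\varrho^2+\cosh^2\!\varrho\,d\tau^2+\sinh^2\!\varrho\,d\theta^2$, with $\tau\to\pm\infty$ towards $B^\pm$. Let $\chi$ be a compactly supported Lipschitz function that equals $1$ on the segment of $\ell$ between $B^-$ and $B^+$. By Stokes' theorem, the integral of $d\chi\wedge d\hat u$ over each half-plane $\theta=\mathrm{const}$ is $\pm u(a_j)$. We integrate over $\theta$ and use $|d\theta|=1/\sinh\varrho$. As $d\hat u$ vanishes off $\wt X$, the Cauchy--Schwarz inequality gives
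\begin{equation}\label{eq:cs}
|u(a_j)|^2\le I(\chi)\int_{\operatorname{supp}\chi}|d\hat u|^2,\qquad I(\chi)=\int_{\wt X}|d\chi|^2\,dm,
\end{equation}
where $dm=d\!\vol/\sinh^2\!\varrho=\coth\varrho\,d\varrho\,d\tau\,d\theta$.

Put $r=L^{4/3}$ and $e^T=L^{2/3}$. Take $\chi=\chi_1(\varrho)\chi_2(|\tau|)\chi_3(|f|)$. The three factors decrease linearly from $1$ to $0$ on $[r/2,r]$, $[T-1,T]$ and $[L/2,L]$ respectively, and are constant elsewhere. We estimate their contributions to $I(\chi)$ in turn.

The contribution of $d\chi_1$ is at most $CT/r$.

For the other two, by symmetry we consider only $\tau\ge0$. Use upper half-space coordinates $(w,z)$ in which $B^+$ is centered at infinity, $|w|=e^\tau\tanh\varrho$ and $z=e^\tau/\cosh\varrho$. On $\wt X$ we have $z\le C$, and so $\varrho\ge\tau-C$. Since $|d\tau|=1/\cosh\varrho$, the contribution of $d\chi_2$ is at most $Ce^{-2T}$.

The contribution of $d\chi_3$ is at most $CL^{-2}m(\mathcal A)$, where
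\[\mathcal A=\{y\in\wt X:\ \varrho\le r,\ 0\le\tau\le T,\ L/2\le|f|\le L\}.\]
The part of $\wt X$ with $\varrho\le1$ is compact, so $\varrho\ge1$ on $\mathcal A$. Hence $c\le|w|\le e^T$ and $e^{-r}\le z\le C$ on $\mathcal A$. Moreover $dm=z^2|w|^{-2}d\!\vol$.

Tile the $w$-plane by the translates $g\Pi$ of a period parallelogram of the stabilizer of $B^+$, and write $|g|$ for the Euclidean translation length. The tiles that meet $|w|\le e^T$ have $|\deg g|\le Ce^T\le L/4$. So $g^{-1}$ carries the part of $\mathcal A$ above $g\Pi$ into the set $\mathcal Y$ of Lemma~\ref{lem:diffusion}, with $2r$ in place of $r$. It preserves $z$, and above $\Pi$ we have $z\le Ce^{-d(o,y)}$. Therefore
\[m(\mathcal A)\le C\sum_{|g|\le Ce^T}(1+|g|)^{-2}\cdot r^2L^{-2}\log L\le CTr^2L^{-2}\log L.\]
Altogether $I(\chi)\le CL^{-4/3}(\log L)^2\le CL^{-5/4}$. Combine this with \eqref{eq:energy} and \eqref{eq:cs}, and replace $L$ by $L/2$.
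\end{proof}

\section{The parity obstruction}\label{sec:parity}
From now on we work with $n=\infty$ and omit it from the notation $\Gamma,\Gamma',\cU,\K,R,P$. All $R$-modules are left modules of finite dimension over $\K$.

We use the generalized singular numbers $\mu_\varepsilon(x)$ of $x\in\cU$, for $\varepsilon>0$; see \cite{FK}. They are unchanged by multiplication by elements of $\Gamma'$ and by conjugation by elements of $\Gamma$. They satisfy
\[\mu_{2\varepsilon}(x+y)\le\mu_\varepsilon(x)+\mu_\varepsilon(y),\qquad\mu_{2\varepsilon}(xy)\le\mu_\varepsilon(x)\mu_\varepsilon(y),\]
and $\mu_\varepsilon(x)\le\varepsilon^{-1/2}\|x\|_2$ for $x\in\ell^2\Gamma'\subset\cU$. A subset of $\cU$ is \emph{bounded} if each $\mu_\varepsilon$ is bounded on it. A sequence \emph{tends to zero in measure} if each $\mu_\varepsilon$ tends to zero along it.

\begin{definition}
An $R$-module is \emph{bounded} if, for each of its elements $x$, the coordinates of the vectors $\gamma x$, $\gamma\in\Gamma$, in a fixed $\K$-basis form a bounded set.
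\end{definition}

By the inequalities above, this does not depend on the basis, and it passes to submodules and quotients. Call a space with a map to $B\Gamma$ \emph{tame} if its homology with coefficients in $R$ is finite-dimensional and has only bounded composition factors.

\begin{lemma}\label{lem:tame}
Let $Q$ be a finite complex. Then $Q\times S^1$ is tame whenever the circle has nonzero degree. The exterior of a graph knot is tame whenever the meridian has nonzero degree.
\end{lemma}
\begin{proof}
The only homology of a circle $h$ of degree $\pm d\ne0$ is $R/R(h-1)$, with basis $1,t,\dots,t^{d-1}$. Elements of $\Gamma$ permute this basis up to factors in $\Gamma'$, so this module is bounded. By Mayer--Vietoris, a union of two tame spaces along a tame one is tame. Induction on cells gives the first claim.

The exterior of $J\#J'$ is the union of $X_J$ and $X_{J'}$ along a meridional annulus. The exterior of the $(p,q)$-cable of $J$ is the union of $X_J$ and a solid torus along an annulus. Here the meridian of $J$ and the cores of the solid torus and of the annulus are homologous to $p$, $q$ and $pq$ meridians. The second claim follows by induction.
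\end{proof}

\begin{proposition}\label{prop:unbounded}
Let $K$ be a hyperbolic fibered summand for which $G=\pi_1X_K$ injects into $\Gamma$. Then $H_1(X_K,\partial X_K;R)$ has no nonzero bounded subquotient.
\end{proposition}
\begin{proof}
Take $t\in G$. In the notation of Section~\ref{sec:estimate}, the module is $R\otimes_{\Z G}D$, and it is spanned over $\K$ by $a_1,\dots,a_k$. Let $V$ be a quotient of it, and let $x\in V$ lie in a bounded submodule. We must show that $x=0$.

Let $\cV$ be the space of $\K$-linear maps $u\colon V\to\cU$ with $u(a_i)\in\ell^2\Gamma'$ for all $i$. It is a closed subspace of $(\ell^2\Gamma')^k$, because it is cut out by linear equations over $\K$, and these are continuous in measure. It separates the points of $V$. Indeed, a $\K$-linear map $V\to\K$ belongs to $\cV$ after right multiplication by a suitable nonzero projection.

Let $\tr$ denote the coefficient of the identity. To $u\in\cV$ we assign the function
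\[U(\gamma,i)=\tr u(\gamma a_i),\qquad\gamma\in\Gamma,\quad1\le i\le k.\]
Its $\ell^2$-norm at level $n$, that is, on $\{\deg\gamma=n\}$, is given by $\|U\|_n^2=\sum_i\|u(t^na_i)\|_2^2$. Each $t^{\pm1}a_i$ is a $\Z S$-combination of the $a_j$, so any two of these norms are equivalent. The space of such functions, which we identify with $\cV$, is invariant under left translation by $\Gamma$. Translation by $\gamma$ corresponds to replacing $u$ by $v\mapsto\gamma^{-1}u(\gamma v)\gamma$.

Apply Proposition~\ref{prop:capacity} to the homomorphism $a\mapsto\tr u(\gamma a)$ on $D$. Since $G$ injects into $\Gamma$, we get
\begin{equation}\label{eq:pointwise}
|U(\gamma,i)|^2\le CL^{-5/4}\sum_{|n-\deg\gamma|\le L}\|U\|_n^2.
\end{equation}

Let $\cV^\pm$ consist of those $U$ with $\sum_{\pm n\ge0}\|U\|_n^2<\infty$. We claim that $\cV^++\cV^-$ is dense in $\cV$. Letting $L\to\infty$ in \eqref{eq:pointwise} shows that $\cV^+\cap\cV^-=0$. So it suffices to prove that $\dim\cV^++\dim\cV^-=\dim\cV$, where $\dim$ is the von Neumann dimension over $\Gamma'$. Here $\cV^\pm$ carries the $\ell^2$-norm over the levels $\pm n\ge0$.

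For a finite interval $I\subset\Z$, restriction embeds $\cV$ as a closed subspace of the $\ell^2$-functions on the levels in $I$. Computing the trace of the orthogonal projection onto it, we find
\[\dim\cV=\sum_{n\in I}m_I(n),\qquad m_I(n)=\sum_{i=1}^k\ \sup_{0\ne U\in\cV}\frac{|U(t^n,i)|^2}{\sum_{l\in I}\|U\|_l^2}.\]
In the same way $\dim\cV^\pm=\sum_{\pm n\ge0}m^\pm(n)$, where $m^\pm$ is defined using $\cV^\pm$ and the half-line.

Consider the $\ell^2$-functions on the levels $n\ge0$ that agree with an element of $\cV$ on $[0,L]$. As $L$ grows, these closed subspaces decrease to $\cV^+$, so their projections converge strongly. Hence $m_{[0,L]}(n)\to m^+(n)$, and likewise $m_{[-L,0]}(-n)\to m^-(-n)$. By translation invariance,
\[\dim\cV=\sum_{n=0}^Lm_{[0,2L+1]}(n)+\sum_{n=0}^Lm_{[-2L-1,0]}(-n).\]
By \eqref{eq:pointwise}, the $n$th term of each sum is at most $C(1+n)^{-5/4}$. Dominated convergence proves the claim.

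Finally, write $t^{-n}x=\sum_ic_{i,n}a_i$, where the $c_{i,n}\in\K$, $n\in\Z$, form a bounded set. Then
\[u(x)=\sum_i(t^nc_{i,n}t^{-n})\,u(t^na_i)\qquad\text{for all }n.\]
If $u\in\cV^\pm$, the right side tends to zero in measure as $n\to\pm\infty$, so $u(x)=0$. By density and continuity in measure, $u(x)=0$ for all $u\in\cV$. Hence $x=0$.
\end{proof}

\begin{theorem}\label{thm:parity}
Let $W$ be a slice disc exterior for $K^1\#\cdots\#K^m\#J$, where the $K^j$ are hyperbolic fibered knots and $J$ is a graph knot. If each map $H_1(F_{K^j};\Q)\to H$ is injective, then $m$ is even.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:loop}, each $\pi_1X_{K^j}$ injects into $\Gamma$. In particular the longitude of $K^j$ is nontrivial in $\Gamma'$, so $H_*(\partial F_{K^j};\K)=0$. By Mayer--Vietoris, $H_1(\Sigma;\K)$ is an orthogonal sum of $R$-modules $V_0\oplus V_1$, where
\[V_0=H_1(X_0;R),\qquad V_1=\bigoplus_jH_1(F_{K^j};\K)=\bigoplus_jH_1(X_{K^j},\partial X_{K^j};R),\]
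and $X_0$ is the closure of $M\setminus\bigcup_jX_{K^j}$.

The manifold $X_0$ is the union of $X_J$ and $Q\times S^1$ along a torus, where $Q$ is a planar surface and the circle is a meridian. So all composition factors of $V_0$ are bounded, by Lemma~\ref{lem:tame}. No composition factor of $V_1$ is bounded, by Proposition~\ref{prop:unbounded}.

The module $P/((P\cap V_0)\oplus(P\cap V_1))$ is a subquotient of both $V_0$ and $V_1$, so it is zero. As $P=P^\perp$, the subspace $P\cap V_1$ is its own orthogonal complement in $V_1$. Thus $\dim V_1$ is even. But $\dim V_1=\sum_j(2g(K^j)-1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
L-space knots are fibered \cite{Ni} and strongly quasipositive \cite{Hedden}, so it suffices to prove the second statement. Suppose that $L=K^1\#\cdots\#K^m\#J_-$ is smoothly concordant to $J_+$. Here the $K^j$ are hyperbolic, fibered and strongly quasipositive, and $J_\pm$ are sums of algebraic knots.

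Both $L$ and $J_+$ are strongly quasipositive, so their genera equal their smooth slice genera \cite{Rudolph2}. Hence $g(L)=g(J_+)$. By Corollary~\ref{cor:inject}, the homology of $F_L$ injects into $H$, for any slice disc of $L\#-J_+$. By Theorem~\ref{thm:parity}, $m$ is even.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:top}]
For (1), Corollary~\ref{cor:inject} gives $g(K)+g(J_-)\ge g(J_+)$. Equality would contradict Theorem~\ref{thm:parity}, exactly as above.

For (2), suppose that $K\#J$ is slice for a graph knot $J$. By Theorem~\ref{thm:parity}, the kernel $E$ of $H_1(F_K;\Q)\to H$ is nonzero. It is $t$-invariant, and it is isotropic by Lemma~\ref{lem:lagrangian}. Let $f$ be its characteristic polynomial. Since $E\subset E^\perp$ and $H_1(F_K;\Q)/E^\perp\cong E^*$, the product $f(t)f(t^{-1})$ divides $\Delta_K$.
\end{proof}

\section{The family $K_n$}\label{sec:kn}
As in \cite[Section 6]{BT}, we study the root of $\Delta_{K_n}$ on the unit circle that is closest to $1$. The Alexander polynomial computed in \cite[Section 4]{BT} can be written as
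\[(t+1)\Delta_{K_n}(t)=t^{2n+8}A(t)+t^9A(t^{-1}),\qquad A(t)=t^9-t^7+t^5-t+1.\]
Put $e^{-6iu}A(e^{iu})=x(u)+iy(u)$, so that
\[x=\cos3u-\cos5u+\cos6u,\qquad y=\sin3u-2\sin u+\sin5u-\sin6u.\]
On $(0,\pi/12]$ we have $x>0$, $x'<0$ and
\[y'=5(\cos5u-\cos6u)+(\cos3u-\cos6u)-2(\cos u-\cos3u)\ge5u\sin5u-4u\sin3u>0.\]
So $\vartheta=\arctan(y/x)$ increases from $0$ on this interval. There, $\Delta_{K_n}(e^{iu})$ equals a nowhere vanishing function times
\begin{equation}\label{eq:phase}
\cos\bigl((n+\tfrac{11}2)u+\vartheta(u)\bigr).
\end{equation}
Let $u_n\in(0,\pi/12)$ be the point where the argument of this cosine is $\pi/2$. Then $e^{iu_n}$ is a simple root of $\Delta_{K_n}$, and it has the smallest positive argument among the roots on the unit circle.

\begin{lemma}\label{lem:irrational}
The number $e^{iu_n}$ is not a root of unity.
\end{lemma}
\begin{proof}
Otherwise its Galois conjugates are roots too, so $u_n=2\pi/N$ for an integer $N>24$. The equation defining $u_n$ becomes
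\[\nu(N)=4n+22,\qquad\text{where }\nu(N)=N-\frac{4\vartheta(u)}u,\quad u=\frac{2\pi}N.\]
On our interval $y'''\le66$ and $x''\ge-20$, whence $y\le11u^3$ and $x\ge1-10u^2$. For $N\ge47$ this gives $0<4\vartheta(u)/u\le44u^2/(1-10u^2)<1$, so $\nu(N)$ is not an integer.

If $N\le46$, then $n\le5$. The function $\nu(N)=N(1-2\vartheta(2\pi/N)/\pi)$ is increasing. Its values, to within $0.01$, show that it skips $4n+22$:
\[\begin{array}{c|ccccc}
4n+22&26&30&34&38&42\\\hline
N&28&32&35&39&43\\
\nu(N)&24.77&29.75&33.21&37.63&41.91\\
\nu(N+1)&26.07&30.92&34.33&38.71&42.97
\end{array}\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:summand}]
Let $\Psi_n(K)\in\Z$ be half the jump of the Tristram--Levine signature of $K$ at $e^{iu_n}$. This is a homomorphism on the topological concordance group. It vanishes unless $e^{iu_n}$ is a root of $\Delta_K$, and it equals $\pm1$ if this root is simple.

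By Lemma~\ref{lem:irrational}, $\Psi_n$ vanishes on algebraic knots. For $m\ne n$, the expression \eqref{eq:phase} for $K_m$ takes the value $-\sin((m-n)u_n)$ at $u_n$, and this is nonzero by the same lemma. Thus $\Psi_n(K_m)=\pm\delta_{mn}$. The $u_n$ are distinct, so only finitely many $\Psi_n$ are nonzero on a given knot. Hence $K\mapsto\sum_n\Psi_n(K_n)\Psi_n(K)\,K_n$ retracts either quotient group onto the subgroup that the $K_n$ freely generate.
\end{proof}

\end{document}
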